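# Multisecant lines and higher normality: the Peskine–Van de Ven conjecture and Zak's conjecture in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Palatini scroll is the only smooth threefold in $\mathbf P^5$ that is not quadratically normal, as conjectured by Peskine and Van de Ven. We also prove Zak's vanishing conjecture for smooth varieties of codimension two. For smooth varieties of dimension $n$ and arbitrary codimension $c$, we prove it for all twists $j$ with $2\le j\le n/(3(c-1))$.

## 1. Introduction

Throughout, $X\subset\mathbf P^N$ is a smooth irreducible complex projective variety of dimension $n$ and codimension $c\ge2$. It is *$j$-normal* if $H^1(\mathcal I_X(j))=0$. We consider two problems.

**The Peskine–Van de Ven conjecture** ([S, Problem 5], [DMS]). A smooth threefold in $\mathbf P^5$ is $2$-normal unless it is a Palatini scroll, that is, the degeneracy locus of a map $\mathcal O^4\to\Omega_{\mathbf P^5}(2)$.

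**Zak's vanishing conjecture** (see [DM]), in the smooth case. If $i\ge1$, $j\ge0$ and $i+j<n/(c-1)$, then $H^i(\mathcal I_X(j))=0$.

### Previous results

The case $j=0$ follows from Barth's theorem [Ba]. The case $i=j=1$ is Zak's theorem on linear normality [Z]: a smooth $n$-fold in $\mathbf P^N$ is $1$-normal if $3n>2(N-1)$.

In codimension two, $2$-normality is known for $N\ge10$ by Peternell–Le Potier–Schneider [PLS] and Ein [E]. Ran [R2] proved $j$-normality for $N\ge3j^2+2j+2$. Alzati and Ottaviani [AO] obtained vanishing in a range of the form $N\ge i+4j+O(1)$. The conjectured range is $N\ge i+j+3$. De Poi, Mezzetti and Sierra [DMS] showed that if $X$ is not $(n-1)$-normal, then the $n$-tuple curve of a general projection is reducible.

In arbitrary codimension, Brandigi [Br] proved $j$-normality when the $(j+1)$-secant lines fill $\mathbf P^N$, $n\ge2(c+1)j+c$, and $n>(j+1)((c+1)j-1)$.

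### New results

Call a line *$k$-secant* if it lies in $X$ or meets $X$ in length at least $k$. Let $Y_k\subset\mathbf P^N$ be the union of these lines.

**Theorem A.** *Let $c=2$ and $n\ge2$.*

1. *$H^i(\mathcal I_X(j))=0$ whenever $i\ge1$, $j\ge0$ and $i+j<n$.*
2. *$X$ is $(n-1)$-normal unless it is a Veronese surface in $\mathbf P^4$ or a Palatini scroll in $\mathbf P^5$.*

Part 1 is Zak's vanishing conjecture in codimension two. Part 2 is Severi's theorem for $n=2$ and the Peskine–Van de Ven conjecture for $n=3$. For general $n$ it answers, for smooth varieties, a question raised in [DM].

**Theorem B.** *For any $c\ge 2$ and $j\ge0$, we have*
$$H^i(\mathcal I_X(j))=0\qquad\text{for }1\le i\le n-(j+1)(c-1)$$
*in each of the following cases:*

- *(a) $Y_{j+1}=\mathbf P^N$;*
- *(b) $j\ge2$ and $n\ge3j(c-1)$.*

This range of $i$ contains the one conjectured by Zak. Case (b) rests on a low-degree form of Hartshorne's complete intersection conjecture.

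**Theorem C.** *Let $j\ge2$ and $n\ge3j(c-1)$. The forms of degree at most $j$ vanishing on $X$ generate the ideal of an irreducible complete intersection $W$, possibly $\mathbf P^N$. It is smooth along $X$, and $W=X\cup Y_{j+1}$.*

We do not settle Zak's conjecture when $c\ge3$, $(j+1)(c-1)<n<3j(c-1)$ and $Y_{j+1}\ne\mathbf P^N$.

### Method

Beheshti and Eisenbud [BE] study the subsheaf of the normal bundle of a linear space that consists of the deformations preserving its intersection with $X$. When the linear space moves freely, this subsheaf is positive, and the positivity makes the intersection conditions independent. We apply their idea inside a complete intersection containing $X$ to construct equations of $X$. In codimension two we use the sharper form proved by Gruson and Peskine [GP].

The use of $(j+1)$-secants to study $j$-normality goes back to Ran [R2]. The function $z$ of §5 is a local version of the variety of secant conics in [DMS].

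## 2. Secant lines

Write $\mathbf P^N=\mathbf P(V)$, and denote affine cones by hats. Let $\Sigma_k$ be the projective scheme of tuples $(L,x_1,\dots,x_k)$, where $L$ is a line and the divisor $Z=x_1+\dots+x_k$ on $L$ is a subscheme of $X$. It is locally defined by $kc$ equations in a smooth variety of dimension $2N-2+k$.

### The secant vector

Let $\phi\in H^0(\mathcal O_L(k))$ define $Z$, and let $x\in Z$ and $p\in\hat L$. Define $\sigma=\sigma(L,Z,x,p)$ in the fibre of $\mathcal N_X(-k)$ at $x$ by
$$\langle dg,\sigma\rangle=\phi(p)\cdot(g|_L/\phi)(x),\qquad g\in\mathcal I_{X,x}.\tag{1}$$
This is independent of the scale of $\phi$, regular in families, and homogeneous of degree $k$ in $p$. It vanishes if $L\subset X$. If $W\supset X\cup L$ is smooth along $X$, then $\sigma$ lies in $\mathcal N_{X/W}(-k)$.

### Lines through a point

Let $W\supsetneq X$ be a smooth irreducible projective variety in $\mathbf P^N$. Fix $p\in W\setminus X$ and a vector representing it, also written $p$. Let $G_p\subset\mathbf P(V/p)$ be the scheme of lines in $W$ through $p$.

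After choosing a complement to $p$ in $V$, the other points of such a line are written $v+tp$. Divisors of degree $k$ avoiding $p$ correspond to monic polynomials
$$\phi=t^k+a_1t^{k-1}+\dots+a_k .$$
They are parametrized by the total space $A$ of $\bigoplus_{l=1}^k\mathcal O(l)$ over $G_p$.

Let $M=M_k(p)\subset A$ be the projective subscheme where $Z\subset X$, and let $\pi:D\to M$ be the universal divisor. We use the natural map $D\to X$ to pull bundles back to $D$. Then $\pi_*\mathcal O_D=\bigoplus_{l=0}^{k-1}\mathcal O(-l)$, and (1) gives a map $\sigma_p:\mathcal O_D(k)\to\mathcal N_{X/W}|_D$.

The equations of $M$ say that the local equations of $X$ in $W$ vanish modulo $\phi$. Their differential is a map
$$\delta:T_A|_M\longrightarrow\pi_*(\mathcal N_{X/W}|_D).$$
The vertical tangent bundle of $A\to G_p$ is $\pi_*\mathcal O_D(k)$. On it $\delta=-\pi_*\sigma_p$, because $u\phi\equiv-\epsilon u\dot\phi$ modulo $\phi+\epsilon\dot\phi$.

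**Lemma 1.** *Let $p\in W$ be general. At every point $(L,Z)\in M$ with $Z=L\cap X$, both $A$ and $M$ are smooth, and $\delta$ identifies $\mathcal N_{M/A}$ with $\pi_*(\mathcal N_{X/W}|_D)$.*

*Proof.* This is the argument of [BE]. Put
$$Q=\operatorname{coker}\big(\sigma_p:\mathcal O_Z(k)\to\mathcal N_{X/W}|_Z\big),\qquad F=\ker(\mathcal N_{L/W}\twoheadrightarrow Q).$$
Stratify the space of lines in $W$ not contained in $X$ by smooth strata on which the length of the intersection with $X$ is constant. The intersections form a flat family over each stratum. Hence the tangent space to the stratum at $L$ lies in $H^0(F)$.

Since $p$ is general, generic smoothness shows that $H^0(F)$ generates $F$ at $p$. So $F$ and $\mathcal N_{L/W}$ are sums of line bundles of nonnegative degree. It follows that $G_p$ is smooth at $L$ and that $H^1(F(-p))=0$. Therefore
$$T_LG_p=H^0(\mathcal N_{L/W}(-p))\longrightarrow Q$$
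is onto. This is the map induced by $\delta$ modulo vertical vectors, so $\delta$ is onto. ∎

For $W=\mathbf P^N$ we also use the following theorem.

**Theorem (Gruson–Peskine [GP]).** *Let $p\in\mathbf P^N$ be general and $k_1,\dots,k_r>0$. The scheme of tuples $(L,x_1,\dots,x_r)$ with $p\in L$ and $\sum k_ax_a\subset X$ is empty or smooth of pure dimension $N-1+r-c\sum k_a$.*

By finite flat descent, $M_k(p)$ and $D$ are then smooth of dimension $N-1-k(c-1)$. So $\delta$ is onto everywhere.

## 3. The vanishing theorem

An *envelope* of $X$ is an integral complete intersection $W\supseteq X$ that is smooth along $X$. We allow $W=\mathbf P^N$. Since $\operatorname{Sing}W$ misses $X$, it has dimension at most $c-1$.

**Proposition 2.** *If $X$ has an envelope $W\subset Y_{j+1}$, then $H^i(\mathcal I_X(j))=0$ for $1\le i\le n-(j+1)(c-1)$.*

Put $k=j+1$, and fix
$$0\le q<n-k(c-1),\qquad s\in H^q(X,\mathcal O(j)).$$
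We must show that $s$ comes from $H^q(\mathbf P^N,\mathcal O(j))$.

Let $\mathcal L_k\to\Sigma_k$ be the universal line and $\mathcal Z_k\subset\mathcal L_k$ the universal divisor. The bundle $\mathcal O(j)(-\mathcal Z_k)$ has degree $-1$ on the fibres, so it has no cohomology. Hence there is a unique class
$$\tilde s\in H^q(\mathcal L_k,\mathcal O(j))$$
that agrees with $s$ on $\mathcal Z_k$. The next lemma says that $\tilde s$ also agrees with $s$ at any further intersection point of the line with $X$.

**Lemma 3.** *Let $B$ be a smooth variety with a morphism $(L,x_0,\dots,x_k):B\to\Sigma_{k+1}$. Regard $x_0$ as a point on the line of $(L,x_1,\dots,x_k)$, giving a map $B\to\mathcal L_k$. Then $\tilde s$ and $s$ have the same pullback to $H^q(B,x_0^*\mathcal O(j))$.*

*Proof.* Write $\rho:\mathcal L\to\Sigma_{k+1}$ for the universal line and $\mathcal Z$ for the universal divisor, which has degree $j+2$.

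*Step 1: the error term.* The line bundle $\mathcal I_{\mathcal Z}\otimes T_\rho(j)$ has degree zero on the fibres. Relative duality therefore identifies its direct image with $R^1\rho_*\mathcal I_{\mathcal Z}(j)$. The connecting homomorphism becomes a map
$$\Phi:\rho_*\mathcal O_{\mathcal Z}(j)\longrightarrow\rho_*(\mathcal I_{\mathcal Z}\otimes T_\rho(j)).$$
In a local affine coordinate, represent $u$ by a polynomial of degree at most $k$, and let $u_k$ be its coefficient of $t^k$. With a suitable choice of sign,
$$\Phi(u)=u_k\prod_{a=0}^k(t-t_a)\,\partial_t .$$
The derivative of this twisted vector field at its zero $t_0$ is $u_k\prod_{a\ge1}(t_0-t_a)$. By Newton's formula this equals $u(t_0)-\tilde u(t_0)$, where $\tilde u$ is the polynomial of degree at most $j$ interpolating $u$ on $x_1+\dots+x_k$.

Applying $\Phi$ to $s$ gives a class $\theta\in H^q(\mathcal L,\mathcal I_{\mathcal Z}\otimes T_\rho(j))$. By the computation just made, it suffices to show that $\theta$ maps to zero in
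$$H^q\big(\mathcal L_B,\mathcal O(-x_0)\otimes T_\rho(j)\big),\qquad \mathcal L_B=\mathcal L\times_{\Sigma_{k+1}}B.\tag{2}$$

*Step 2: Du Bois complexes.* The scheme $\mathcal L$ may be singular and nonreduced. We use the Du Bois complex $\underline\Omega^0_{S,R}$ of a projective scheme $S$ and a closed subscheme $R$. It has the following standard properties [DB], [Ko].

- There is a map $\mathcal I_R\to\underline\Omega^0_{S,R}$, functorial for maps of pairs. It is an isomorphism if $S$ and $R$ are smooth.
- $\mathbb H^m(\underline\Omega^0_{S,R})=\operatorname{Gr}_F^0H^m_c(S\setminus R,\mathbf C)$.
- For a general member $\Theta$ of a base point free linear system, there is a distinguished triangle $\underline\Omega^0_{S,R}(-\Theta)\to\underline\Omega^0_{S,R}\to\underline\Omega^0_{\Theta,R\cap\Theta}$.

The last two properties and the exactness of $\operatorname{Gr}_F^0$ give
$$H^m_c(S\setminus(R\cup\Theta),\mathbf C)=0\ \Longrightarrow\ \mathbb H^m(\underline\Omega^0_{S,R}(-\Theta))=0.\tag{3}$$

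Let $\mathcal O_G(1)$ be the Plücker bundle, so that $T_\rho=\mathcal O(2)\otimes\mathcal O_G(-1)$. Put $K=\underline\Omega^0_{\mathcal L,\mathcal Z}\otimes\mathcal O_G(-1)$. Both $\mathcal L_B$ and its section $x_0$ are smooth, so the map to (2) factors through $\mathbb H^q(K(j+2))$. We show that this group is zero.

*Step 3: vanishing.* The scheme $\mathcal L$ is locally defined by $(k+1)c$ equations in a smooth variety of dimension $2N+k$. Put
$$w=2N+k-(k+1)c=N+n-k(c-1).$$
For $a\ge1$, the bundle $\mathcal O(a)\otimes\mathcal O_G(1)$ is very ample on the variety of flags $(L,p)$. Let $\Theta\subset\mathcal L$ be the pullback of a general member of its linear system.

The map from $\mathcal L\setminus\mathcal Z$ to the flag variety is affine, since each $x_a$ lies on the affine line $L\setminus\{p\}$. So $U=\mathcal L\setminus(\mathcal Z\cup\Theta)$ is affine.

Restriction to a hypersurface lowers perverse degree by at most one, so $\mathbf C_U\in{}^pD^{\ge w}$. Artin's vanishing theorem then gives $H^m_c(U,\mathbf C)=0$ for $m<w$; see [BBD, §4.1] for both facts. By (3),
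$$\mathbb H^m(K(-a))=0\qquad(m<w,\ a\ge1).$$

The linear resolution of the $(j+3)$-rd power of the irrelevant ideal gives a resolution $0\to F_N\to\dots\to F_0\to\mathcal O(j+2)\to0$ on $\mathbf P^N$. Here $F_l$ is a sum of copies of $\mathcal O(-1-l)$. Since $q+N<w$, it follows that $\mathbb H^q(K(j+2))=0$. ∎

**Lemma 4.** *Let $\mu:T\to P$ be a generically finite surjection of smooth projective varieties, and let $E\subset P$ be a smooth irreducible divisor. Suppose that $\mu^*E=\sum m_lE_l$ has simple normal crossing support. Let $\mathcal H$ be a line bundle on $P$, and let $s\in H^q(E,\mathcal H)$. If some $z\in H^q(T,\mu^*\mathcal H)$ restricts to $\mu^*s$ on every $E_l$, then $s$ extends to $P$.*

*Proof.* Write $\mu_l:E_l\to E$. Define the traces $\mu_*$ and $\mu_{l*}$ as the Serre duals of pullback of top-degree forms.

If $y$ and $y_l$ are local equations of $E$ and $E_l$, then $\mu^*(dy/y)-\sum m_l\,dy_l/y_l$ is holomorphic. So pullback gives a morphism from the first of the following exact sequences to the second:
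$$0\to\omega_P\to\omega_P(E)\to\omega_E\to0,$$
$$0\to\omega_T\to\textstyle\sum_l\omega_T(E_l)\to\bigoplus_l\omega_{E_l}\to0 .$$
On the last terms it is $(m_l\mu_l^*)_l$. After twisting by $\mathcal H^{-1}$, the connecting maps are dual to restriction. Hence
$$(\mu_*z)|_E=\sum m_l\,\mu_{l*}(z|_{E_l})=\Big(\sum m_l\deg\mu_l\Big)s ,$$
where $\deg\mu_l=0$ if $\mu_l$ is not dominant. The coefficient is positive. ∎

*Proof of Proposition 2.* We may assume $W\ne X$. Let $P\to W$ be a resolution that is the blow-up of $X$ over $W^{\rm sm}$, and let $E$ be the preimage of $X$.

Since $W\subset Y_k$, there is a smooth projective variety $T$ with a map $T\to\mathcal L_k$ whose evaluation lifts to a generically finite surjection $\mu:T\to P$. We may assume that $\mu^*E=\sum m_lE_l$ has simple normal crossing support.

On each $E_l$, the marked point $x_0$ of the line lies in $X$. If $x_0=x_a$ identically for some $a\geq 1$, then $E_l$ maps to $\mathcal Z_k$, and $\tilde s=s$ there by definition. Otherwise $x_0+\dots+x_k\subset X$ holds generically on $E_l$, hence everywhere on it. Then $\tilde s=s$ on $E_l$ by Lemma 3.

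By Lemma 4, the pullback of $s$ to $E$ extends to $P$. Passing from $W^{\rm sm}$ to its blow-up, or from $X$ to $E$, does not change the cohomology of $\mathcal O(j)$. So $s$ extends to $W^{\rm sm}$.

Now $W$ is Cohen–Macaulay, and its singular locus has codimension at least $n-c+2\ge q+2$. So $s$ extends to $W$. Since $W$ is a complete intersection of dimension greater than $q$, it extends to $\mathbf P^N$. ∎

Taking $W=\mathbf P^N$ proves Theorem B(a).

## 4. Constructing equations

We first prove a higher-degree analogue of Zak's theorem on tangencies.

**Lemma 5.** *Let $W$ be an envelope defined by forms of degree at most $k$. Let $T\subset X$ be closed and irreducible with $\dim T>k(c-1)$, and let $\xi:\mathcal N_{X/W}|_T\to\mathcal O_T(k)$ be a homomorphism. Then $\xi(\sigma(L,Z,x,p))=0$ whenever $Z\subset L\cap X$ has degree $k+1$ and $x\in Z\cap T$.*

*Proof.* Such lines lie in $W$, so the expression is defined. By (1) we may assume $L\not\subset X$ and $p\notin\hat X$.

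Fix $p$. Consider the pairs $(x,Z')$ in which $x\in T$ and $Z'$ is a divisor of degree $k$ on $\overline{px}\setminus\{p\}$ with $x+Z'\subset X$. They form a scheme that is finite over $T$. It is locally defined by $kc$ equations in a variety of dimension $\dim T+k$, so all its components have positive dimension.

On this scheme $\xi(\sigma)$ is a section of the anti-ample line bundle $x^*\mathcal O(-1)$. It therefore vanishes at every point. ∎

**Proposition 6.** *Let $j\ge2$, $n\ge3j(c-1)$ and $1\le k\le j$. Let $W\ne X$ be an envelope defined by forms of degree at most $k$, with $W\subset Y_k$ and $W\not\subset Y_{k+1}$. Then there is a form $f$ of degree $k$ such that $W\cap\{f=0\}$ is an envelope of dimension $\dim W-1$.*

*Proof.* Put $b=k(c-1)$. The hypotheses give
$$n\ge3b,\qquad n\ge2b+2,\qquad n\ge b+c+1.\tag{4}$$
For $p\in W\setminus X$, every $k$-secant line through $p$ lies in $W$. These lines form a nonempty closed set whose components have dimension at least $N-1-b$. So the closed set $X_p\subset X$ of their intersection points with $X$ satisfies $\dim X_p\ge N-1-b$.

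*Step 1: a conormal vector field.* Choose a general linear space $\Lambda$ of codimension $c$. It misses $\operatorname{Sing}W$, so $X\cap\Lambda$ and $W\cap\Lambda$ are smooth. Choose a general point $p_0\in W\cap\Lambda$. Then $p_0\notin X\cup Y_{k+1}$.

Form $M=M_k(p_0)\subset A$ and $\pi:D\to M$ for the pair $X\cap\Lambda\subset W\cap\Lambda$. Every $(L,Z)\in M$ has $Z=L\cap X$. Hence $M\to\mathbf P(\hat\Lambda/p_0)=\mathbf P^{n-1}$ and $D\to X$ are closed immersions.

By Lemma 1, $M$ is smooth. It is nonempty, and its components have dimension at least $n-1-b$. By (4), any two components meet, so $M$ is irreducible. Also $3\dim M\ge2n-3>2(n-2)$, so Zak's theorem shows that $M$ is $1$-normal.

The coefficient $a_1\in H^0(\mathcal O_M(1))$ is therefore the restriction of a linear form $\ell$. The section $\ell-a_1$ of $\mathcal O_A(1)$ vanishes on $M$. By Lemma 1, its differential is a map
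$$\lambda:\pi_*(\mathcal N_{X/W}|_D)\to\mathcal O_M(1).$$
Let $\tau:\pi_*\mathcal O_D(k)\to\mathcal O_M(1)$ extract the coefficient of $t^{k-1}$. Restricting to vertical tangent vectors gives $\lambda\circ\pi_*\sigma_{p_0}=\tau$.

The pairing $(u,u')\mapsto\tau(uu')$ on polynomials modulo a monic polynomial is perfect. Hence $\lambda=\tau\circ\pi_*\xi$ for a unique homomorphism $\xi$, and
$$\xi:\mathcal N_{X/W}|_D\to\mathcal O_D(k),\qquad\xi(\sigma_{p_0})=1.\tag{5}$$
Let $T\subset X$ be a component of $D$. Then $\dim T\ge n-1-b>b$. In particular $T$ meets every $X_p$.

*Step 2: the equation.* Let $B$ be the reduced scheme of tuples $(L,x_1,\dots,x_k,p)$ such that
$$(L,x_1,\dots,x_k)\in\Sigma_k,\qquad L\subset W,\qquad x_1\in T,\qquad p\in\hat L .$$
It is proper over $\hat W$, and it maps onto $\hat W$ by Step 1. On $B$ we have the regular function $u=\xi(\sigma(L,Z,x_1,p))$, homogeneous of degree $k$ in $p$.

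The image of $(p,u):B\to\hat W\times\mathbf C$ is closed and finite over $\hat W$. Choose a component that dominates $\hat W$. The cone $\hat W$ is a complete intersection that is nonsingular in codimension one, so it is normal. The chosen component is therefore the zero set of a monic polynomial in $u$ with coefficients in $\mathcal O(\hat W)$.

Let $f$ be the mean of the roots of this polynomial. It is the restriction to $\hat W$ of a form of degree $k$. For each $p$, the value $f(p)$ is a weighted mean of values of $u$ over $p$. By (5), $f(p_0)=1$.

We claim that $u=0$ over every $p\in\hat X\setminus\{0\}$. If $[p]\in Z$, then $\phi(p)=0$. Otherwise $Z+[p]\subset X$. In that case (1) shows that $\sigma(L,Z,x_1,p)$ is proportional to $\sigma(L,Z+[p],x_1,p')$ for general $p'\in\hat L$, and Lemma 5 applies. So $f$ vanishes on $X$.

*Step 3: smoothness along $X$.* On any $k$-secant line through $p_0$, we have $f|_L=\phi/\phi(p_0)$. By (1), $\langle df,\sigma\rangle=1$ at the points of $Z$. Thus $df\in H^0(\mathcal N^*_{X/W}(k))$ has no zero on $X_{p_0}$.

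If $df$ had a zero on $X$, its zero locus would have dimension at least $n-c$. By (4) it would then meet $X_{p_0}$. So $df$ vanishes nowhere, and the complete intersection $W'=W\cap\{f=0\}$ is smooth along $X$.

Every component of $W'$ has dimension at least $n\ge c$, so it meets $X$. As $X$ is connected and lies in the smooth locus, $W'$ is irreducible. It is Cohen–Macaulay and generically reduced, hence integral. ∎

*Proof of Theorems C and B(b).* Start with $W=\mathbf P^N=Y_1$ and $k=1$. While $W\ne X$ and $k\le j$, increase $k$ if $W\subset Y_{k+1}$, and otherwise shrink $W$ using Proposition 6.

The process ends with an envelope $W$, defined in degrees at most $j$, such that $W=X$ or $W\subset Y_{j+1}$. Every form of degree at most $j$ vanishing on $X$ also vanishes on $Y_{j+1}$. So $W=X\cup Y_{j+1}$, and all such forms lie in the ideal of $W$. This proves Theorem C.

Theorem B(b) is clear if $W=X$, and otherwise it follows from Proposition 2. ∎

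## 5. Codimension two

From now on $c=2$ and $N=n+2$. For $n=2$, Theorem A follows from connectedness and Severi's theorem. Assume $n\ge3$.

We use the following known dichotomy: *either $X$ is arithmetically Cohen–Macaulay, or $Y_n=\mathbf P^N$.*

- For $n=3$, Kwak [Kw] proves that $Y_3\ne\mathbf P^5$ forces $X$ to lie on a quadric. Such threefolds are arithmetically Cohen–Macaulay [DP, Proposition 5.1].
- For $n\ge4$, Ran's results [R1] show that $Y_n\ne\mathbf P^N$ forces $X$ to be a complete intersection. The deduction is written out in the proof of the last corollary of [DMS].

Theorem A is clear in the arithmetically Cohen–Macaulay case, so assume $Y_n=\mathbf P^N$. Then $Y_{j+1}=\mathbf P^N$ for all $j<n$, and **Theorem A(1) follows from Theorem B(a).**

### The curve of $n$-secants

Let $p\in\mathbf P^N$ be general. By the Gruson–Peskine theorem, $M=M_n(p)$ and its universal divisor $D$ are smooth curves. Only finitely many $(n+1)$-secants pass through $p$, and each meets $X$ in exactly $n+1$ reduced points. Hence
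$$\iota:M\to\mathbf P(V/p)=\mathbf P^{n+1}$$
is unramified and generically injective. Its normal bundle $\mathcal N_\iota$ has rank $n$. At all but finitely many points of $M$, the divisor $Z$ is reduced and equals $L\cap X$.

Let $C$ be a component of $M$, of degree $m$ and genus $g$. Put $D_C=\pi^{-1}(C)$ and $\nu_C=\deg(\mathcal N_X|_{D_C})$.

The curve $D_C$ is connected. Otherwise $\phi$ would split into two monic factors without a common root anywhere on $C$. Their resultant would be a nowhere vanishing section of a positive power of $\mathcal O_C(1)$, which is impossible.

Since $\delta$ is onto, there is an exact sequence
$$0\to\bigoplus_{l=1}^n\mathcal O(l)\to\pi_*(\mathcal N_X|_D)\to\mathcal N_\iota\to0 .$$
On $C$ the middle term has degree $\nu_C-n(n-1)m$. Therefore
$$\deg\mathcal N_\iota|_C=(n+2)m+2g-2=\nu_C-\tfrac12n(3n-1)m.\tag{6}$$

**Proposition 7.** *If $X$ is not $(n-1)$-normal, then every component $C$ satisfies*
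$$2\deg\mathcal N_\iota|_C\le n^2m .$$

*Proof.* Let $s\in H^0(\mathcal O_X(n-1))$ be a section that does not extend to $\mathbf P^N$.

*Step 1: a holomorphic function.* Let $p$ vary in a small ball $\Omega\subset V$ over which the curves $M_n(p)$ form a smooth proper family. Let $C_p$ be the continuation of $C$.

For $(L,Z)\in C_p$, let $I_{L,Z}$ be the form of degree $n-1$ on $\hat L$ that agrees with $s$ on $Z$. The value $I_{L,Z}(p)$ is holomorphic on the compact connected curve $C_p$, so it is constant there. It thus defines a holomorphic function $z$ on $\Omega$. Since $\hat L\cap\Omega$ is connected,
$$z=I_{L,Z}\quad\text{on }\hat L\cap\Omega .\tag{7}$$
In particular $z$ is homogeneous of degree $n-1$.

Write $z(p+v)=\sum_lz_l(p,v)$, with $z_l$ homogeneous of degree $l$ in $v$. As $V^*$-valued functions,
$$\partial_pz_l=\partial_vz_{l+1}.\tag{8}$$

Let $\mathcal M\subset\Omega\times V$ be a small connected open piece of the set of pairs $(p,v)$ spanning a line of $C_p$. Choose it so that $L\cap X$ consists of $n$ distinct reduced points $x_a=v+t_ap$. By (7), $z_l$ vanishes on $\mathcal M$ for all $l\ge n$.

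The condition that a nearby line meet $X$ near $x_a$ is a single equation $y_a(p,v)=0$, with
$$dy_a(\dot p,\dot v)=\xi_a(\dot v+t_a\dot p).\tag{9}$$
Here $\xi_a\in V^*$ defines the hyperplane spanned by $L$ and the tangent space to $X$ at $x_a$. Because $M_n(p)$ is a smooth curve, $\xi_1,\dots,\xi_n$ are linearly independent. So $y_1,\dots,y_n$ are coordinates transverse to $\mathcal M$.

The map $x_1:\mathcal M\to\hat X$ is a submersion. Indeed, given a tangent vector $\dot x_1$, put $\dot v=\dot x_1-t_1\dot p$ and solve $\xi_a(\dot x_1)+(t_a-t_1)\xi_a(\dot p)=0$ for $a\ne1$.

It follows that $z_n\not\equiv0$. Otherwise $z$ would be a form of degree $n-1$, and by (7) it would agree with $s$ on an open subset of $\hat X$.

*Step 2: the leading term is diagonal.* Let $r\ge1$ be the least order of vanishing along $\mathcal M$ among the $z_l$ with $l\ge n$. For these $l$, write
$$z_l=P_l(y)+O(y^{r+1}),$$
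where $P_l$ is a form of degree $r$ whose coefficients are functions on $\mathcal M$. By (8), (9) and the independence of the $\xi_a$,
$$\partial P_{l+1}/\partial y_a=t_a\,\partial P_l/\partial y_a .$$
Thus $P_n\ne0$, since otherwise every $P_l$ would vanish. Differentiating again gives $(t_a-t_b)\,\partial^2P_n/\partial y_a\partial y_b=0$. So
$$P_n=\kappa_1y_1^r+\dots+\kappa_ny_n^r .$$

*Step 3: $r\ge2$.* At a point of $\mathcal M$, choose $w_a\in V$ with $\xi_b(w_a)=\delta_{ab}$. By (9), the vector $(\dot p,\dot v)=(w_a,-t_aw_a)$ is tangent to $\mathcal M$. Along it $\dot x_a=\dot t_ap$. Since $L$ is not tangent to $X$, both $t_a$ and $x_a$ are stationary.

Put $I(\alpha,\beta)=I_{L,Z}(\alpha p+\beta v)$. Differentiating (7) along this tangent vector gives
$$(\alpha-t_a\beta)\,(\partial_{w_a}z)(\alpha p+\beta v)=\dot I(\alpha,\beta).$$
Since $I(t_a,1)=s(x_a)$ is stationary, $\dot I$ is divisible by $\alpha-t_a\beta$. So $(\partial_{w_a}z)(p+\beta v)$ is a polynomial of degree at most $n-2$ in $\beta$. Its coefficient of $\beta^{n-1}$ therefore vanishes:
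$$0=\partial_pz_{n-1}(w_a)=\partial_vz_n(w_a).$$
If $r=1$, this says that every $\kappa_a$ is zero, a contradiction.

*Step 4: the discriminant.* Fix a general $p$ over which $P_n\not\equiv0$. The $(n-1)$-st derivatives of $z$ are homogeneous of degree zero. By Euler's identity, $z_n(p,\cdot)$ is thus a form of degree $n$ on $V/p$.

It vanishes to order $r$ along an open part of the immersed curve $C_p$, and hence along all of it. Its term of order $r$ is a nonzero section
$$P\in H^0\big(C_p,\operatorname{Sym}^r\mathcal N_\iota^*\otimes\mathcal O(n)\big).$$
Over a Zariski open subset of $C_p$, the bundle $\mathcal N_\iota^*$ is the direct sum of the lines $\mathbf C\xi_a$, indexed by the sheets of $D_{C_p}$. By Step 2 and analytic continuation, $P$ is diagonal in this decomposition. Since $D_{C_p}$ is irreducible, all $n$ diagonal coefficients are generically nonzero.

So the discriminant of $P$ is not identically zero. Because $r\ge2$, the discriminant has positive degree $\Delta=n(r-1)^{n-1}$ in the coefficients. It is a section of
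$$(\det\mathcal N_\iota^*)^{\otimes r\Delta/n}\otimes\mathcal O(n\Delta).$$
Taking degrees gives $r\deg\mathcal N_\iota|_{C_p}\le n^2m$. By (6) the degree on the left is positive, and it does not depend on $p\in\Omega$. As $r\ge2$, the proposition follows. ∎

## 6. Proof of Theorem A(2)

Suppose that $X$ is not $(n-1)$-normal.

### Dimension at least four

By the Barth–Larsen theorem, $\det\mathcal N_X=\mathcal O_X(\nu)$ for some integer $\nu$. Thus $\nu_C=\nu nm$. Proposition 7 and (6) give
$$2\nu n-n(3n-1)\le n^2,$$
so $\nu\le2n-1$. Therefore $\omega_X=\mathcal O_X(e)$ with $e=\nu-n-3\le N-6$.

Holme and Schneider [HS] proved that a smooth codimension two subvariety of $\mathbf P^N$, $N\ge6$, with $\omega_X=\mathcal O_X(e)$ and $e\le N+1$ is a complete intersection. Complete intersections are projectively normal, so this is a contradiction.

### Threefolds

Let $n=3$ and $d=\deg X$. We show that $d\le10$.

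Proposition 7 reads $2(5m+2g-2)\le9m$. Together with (6), it shows that every component $C$ of $M_3(p)$ satisfies
$$g=0,\qquad m\le4,\qquad\nu_C=17m-2.\tag{10}$$

Consider the smooth surface $S=M_2(p)$. Lopez and Ran [LR] proved that the double locus of a general projection from a point is irreducible when $3n>2(N-1)$. So $S$ is irreducible.

Let $h$ be the ample class $\mathcal O_S(1)$. Then $h^2$ is the number of apparent double points of a general curve section of $X$. If that curve has genus $g_X$, Castelnuovo's bound gives
$$h^2=\binom{d-1}2-g_X\ge\Big\lfloor\frac{(d-1)^2}4\Big\rfloor.\tag{11}$$

Define $\gamma:D\to S$ by $(L,Z,x)\mapsto(L,Z-x)$. Its nonempty fibres are one reduced point, or two reduced points when $L$ is a quadrisecant. So $\gamma$ is unramified and generically injective.

In the total space of $\mathcal O_S(1)$, the curve $D$ is defined by the local equations of $X$ divided by the universal monic quadratic polynomial. Its normal bundle there is therefore $\mathcal N_X(-2)|_D$. The normal bundle of $\gamma$ is the quotient of this by the vertical tangent bundle $\mathcal O_D(1)$. Since $D_C$ has degree $3m$, this quotient has degree $\nu_C-15m=2m-2$ on $D_C$. The curve $\Gamma_C=\gamma(D_C)$ thus satisfies
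$$\Gamma_C^2\ge2m-2,\qquad h\cdot\Gamma_C=3m.\tag{12}$$

*Case 1: some component has $m\ge2$.* The Hodge index theorem, (10) and (12) give
$$h^2\le\frac{9m^2}{2m-2}\le24 .$$
By (11), $d\le10$.

*Case 2: every component is a line in $\mathbf P^4$.* We claim that at most one quadrisecant passes through $p$.

Let $L$ be a quadrisecant through $p$, meeting $X$ in $x_1,\dots,x_4$. Since $M_4(p)$ is reduced, the forms $\xi_1,\dots,\xi_4$ defined as in (9) are independent. Omitting $x_a$ gives a point of a component $C_a$, whose tangent direction is cut out by the three forms $\xi_b$ with $b\ne a$. So $C_1,\dots,C_4$ are four lines through the point $[L]$, and no three are coplanar.

A second quadrisecant would give a component $C_5$ not passing through $[L]$. Any $C_a$ meeting $C_5$ lies in the plane spanned by $C_5$ and $[L]$. So $C_5$ misses at least two of them, say $C_1$ and $C_2$. Then $\Gamma_{C_5}$ is disjoint from $\Gamma_{C_1}+\Gamma_{C_2}$.

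The curves $\Gamma_{C_1}$ and $\Gamma_{C_2}$ meet at $(L,x_3+x_4)$, so $(\Gamma_{C_1}+\Gamma_{C_2})^2>0$ by (12). The Hodge index theorem gives $\Gamma_{C_5}^2<0$, contradicting (12). This proves the claim.

Now take any component $C$. Its lines sweep out a plane $\Pi$, and $D_C\subset\Pi$ is a smooth cubic. The residual scheme $R$ of $D_C$ in $X\cap\Pi$ is a closed subscheme of the universal divisor over $M_4(p)$. So $R$ is reduced and disjoint from $D_C$, and it has at most one point. The excess intersection formula gives
$$d=X\cdot\Pi=(\nu_C-9)+\#R=6+\#R\le7 .$$

In both cases $d\le10$.

Smooth threefolds of degree at most $10$ in $\mathbf P^5$ are classified; see [BSS] and the table in [DP, §7]. Each is arithmetically Cohen–Macaulay, a Palatini scroll, or a scroll of degree $9$ over a K3 surface. The last has a resolution
$$0\to T_{\mathbf P^5}(-6)\to\mathcal O(-4)^6\to\mathcal I_X\to0,$$
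so it is projectively normal. Hence $X$ is a Palatini scroll. ∎
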